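# Möbius disjointness in short intervals for horocycle flows and flows with Ratner's property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that horocycle flows on compact hyperbolic surfaces have the strong MOMO property: on almost every short interval, the Möbius function is orthogonal to all horocycle orbits at once. The same holds for every unipotent flow on a compact quotient of a semisimple Lie group, and for every uniquely ergodic model of a weakly mixing flow with Ratner's property. We deduce that the Bourgain–Sarnak–Ziegler theorem is uniform in the initial point, for every lattice. We also deduce Sarnak's conjecture for typical non-minimal locally Hamiltonian flows in every genus. All averages are ordinary Cesàro averages.

## 1. Introduction

Let $\mathcal M$ be the set of multiplicative functions $g:\mathbb N\to\mathbb C$ with $|g|\le1$. Let $\mu$ be the Möbius function, and write $e(t)=e^{2\pi it}$. For a homeomorphism $T$ of a compact metric space $X$, $f\in C(X)$ and $g\in\mathcal M$, put
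$$\Phi_H(n)=\sup_{x\in X}\Big|\frac1H\sum_{h=1}^H g(n+h)f(T^hx)\Big|,\qquad \mathcal S(N,H)=\frac1N\sum_{n\le N}\Phi_H(n).$$
We call $(T,f)$ **locally orthogonal** to $g$ if $\sup_{N\ge H}\mathcal S(N,H)\to0$ as $H\to\infty$.

Averaging over shifts gives, for every interval $I\subset\mathbb N$ and every $x$,
$$\Big|\sum_{n\in I}g(n)f(T^nx)\Big|\le\sum_{n\in I}\Phi_H(n)+2H\|f\|_\infty. \tag{1}$$
So local orthogonality to $\mu$ for all $f$ implies that
$$\frac1N\sum_{n\le N}\mu(n)f(T^nx)\longrightarrow0 \tag{2}$$
uniformly in $x$. It also implies the **strong MOMO property** of [AKLR]:
$$\frac1{b_K}\sum_{k<K}\Big|\sum_{b_k\le n<b_{k+1}}\mu(n)f(T^{n-b_k}x_k)\Big|\longrightarrow0$$
for all points $x_k$ and all increasing sequences of integers with $b_{k+1}-b_k\to\infty$. Sarnak's conjecture asserts (2) for each $f$ and $x$ when $T$ has zero entropy.

### Previous results

Bourgain, Sarnak and Ziegler [BSZ] proved (2) for each fixed point of a horocycle flow. Peckner [Pe] extended this to unipotent translations. Three questions about horocycle flows remained:

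- Do they have the strong MOMO property?
- Does (2) hold in all their uniquely ergodic models?
- Is (2) uniform in $x$?

See [FKL, Question 5], [KLU, §1] and [KL, §7.2]. The first is listed as open in April 2026 in [ADKL]. The survey [FKL] also raises the question of Möbius disjointness for flows with Ratner's property.

For non-trivial smooth time changes of cocompact horocycle flows, strong MOMO follows from the disjointness of distinct rescalings. This is due to Kanigowski, Lemańczyk and Ulcigrai [KLU] and to Flaminio and Forni [FF]. That route is closed for the horocycle flow itself, whose positive rescalings are all isomorphic.

Disjointness of rescalings is also known for typical Arnol'd flows in genus one, apart from two exceptional ratios [KLU]. Berk and Ulcigrai [BU] proved it for rational rescalings of typical minimal locally Hamiltonian flows. They record that it is open for the mixing components of non-minimal flows in higher genus.

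With *logarithmic* averages, Frantzikinakis and Host [FH] proved Sarnak's conjecture for all systems with countably many ergodic measures. The recent preprint [O] on the ordinary two-point Chowla conjecture determines the spectral measure of $\mu$. This gives orthogonality to systems with singular spectrum, whereas horocycle flows have Lebesgue spectrum. We use neither result.

### New results

A continuous flow $(T_t)$ on a compact metric space $X$ has **property (W)** if, for all $a,b>0$, every ergodic invariant probability measure of the flow $T_{at}\times T_{bt}$ is weakly mixing. Point masses count as weakly mixing. Property (W) allows the rescalings to be isomorphic.

**Theorem A.** *Let $(T_t)$ have property (W), let $\tau\ne0$, and let $f\in C(X)$.*

1. *$(T_\tau,f)$ is locally orthogonal to $\mu$.*
2. *If $\int f\,d\nu=0$ for every flow-invariant probability measure $\nu$, then $(T_\tau,f)$ is locally orthogonal to every $g\in\mathcal M$, uniformly in $g$.*

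**Theorem B.** *Let $\Gamma$ be a cocompact lattice in a connected semisimple Lie group $G$. Every Ad-unipotent one-parameter flow on $G/\Gamma$ has property (W). In particular its time-$\tau$ maps, including those of cocompact horocycle flows, have the strong MOMO property and satisfy (2) uniformly in $x$.*

An ergodic flow has the **finite extension joining property (FEJ)** if every non-product ergodic joining with any ergodic flow has finitely supported conditional measures over that second flow. For weakly mixing flows, Ratner's property implies FEJ [R1]. So do its weak and switchable versions, under the standard almost continuity assumption [FL, Theorem 5.9], [FK, Theorem 4]. In particular, the horocycle flow with Haar measure on $\mathrm{SL}_2(\mathbb R)/\Gamma$ has FEJ for every lattice $\Gamma$ [R1].

**Theorem C.** *Let $T$ be a uniquely ergodic homeomorphism of a compact metric space $X$. Suppose $T$ is measurably isomorphic to a non-zero time map of a weakly mixing flow with FEJ. Then $(T,f)$ is locally orthogonal to $\mu$ for every $f\in C(X)$. If $f$ has mean zero, then $(T,f)$ is locally orthogonal to every $g\in\mathcal M$, uniformly in $g$.*

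This covers all uniquely ergodic models of horocycle flows. As a by-product, it covers the measurably trivial time changes left open in [FF].

**Theorem D.** *Consider the locally Hamiltonian flows on a closed orientable surface of genus at least one that have non-degenerate fixed points and at least one periodic component. For almost every flow in an open dense subset, in the sense of [KKU], every time-$\tau$ map satisfies (2) for every continuous $f$ and every point $x$. On the closure of each minimal component, these maps have the strong MOMO property.*

**Theorem E.** *Let $\Gamma$ be any lattice in $\mathrm{SL}_2(\mathbb R)$, let $u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$, and let $f$ be continuous on the one-point compactification of $\mathrm{SL}_2(\mathbb R)/\Gamma$. Then*
$$\sup_x\Big|\frac1N\sum_{n\le N}\mu(n)f(u_nx)\Big|\longrightarrow0.$$

We do not claim local orthogonality on non-compact quotients. Applied to closed horocycles, it would imply the Fourier uniformity conjecture (see [Pi]). Our theorems give no rate of convergence.

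### The method

Flaminio and Forni [FF] argue in two steps. First, Ratner's rigidity turns a joining of two rescalings into a finite-to-one correspondence. Second, they regard the rescaling as an operator, decompose into its eigendistributions, and eliminate each component because the operator contracts it.

We keep both steps. Finite fibres exclude eigenvalues in the joinings, and this lets us replace correlations at integer times by correlations at real times. In real time, the rescalings $F(t)\mapsto F(pt)$ are diagonalized by the Mellin transform. Their eigenvalues $p^{is}$ have modulus one, but an *average* over primes $p$ contracts, except on a thin set of frequencies $s$. On that set we estimate the multiplicative function itself, by the method of Matomäki and Radziwiłł [MR].

## 2. Dirichlet polynomials

This section adapts the iteration of [MR]. Throughout, $g\in\mathcal M$, $N$ is large, and $K\ge1$. In §§2–3, implied constants are absolute unless indicated. Put
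$$I_K=[-KN,KN],\qquad D(s)=\sum_{N<n\le2N}g(n)n^{-1+is}.$$
We use the mean value theorem
$$\int_{-V}^V\Big|\sum_{n\le M}a_nn^{is}\Big|^2ds\ll(V+M)\sum|a_n|^2. \tag{3}$$
It gives $\int_{I_K}|D|^2\ll K$. We also use the Halász inequality for primes [MR, Lemma 11]: if $\mathcal T\subset[-V,V]$ is $1$-separated, then
$$\sum_{s\in\mathcal T}\Big|\sum_{y\le p\le2y}a_pp^{is}\Big|^2\ll\frac{y}{\log y}\Big(1+|\mathcal T|(\log V)^2e^{-\log y/(\log V)^{7/10}}\Big)\sum|a_p|^2. \tag{4}$$

Let $\mathcal P$ be a set of primes up to $N^{1/4}$ with $L=\sum_{p\in\mathcal P}1/p\ge1$. Its **blocks** are its non-empty intersections with the intervals $[(1+1/L)^i,(1+1/L)^{i+1})$. For a block $B$, put $y_B=\min B$ and
$$P_B(s)=\sum_{p\in B}g(p)p^{-1+is},\qquad R_B(s)=\sum_{N/y_B<m\le2N/y_B}g(m)m^{-1+is}.$$
Since $B\subset[y_B,2y_B)$, we have $|P_B|\le\sum_{p\in B}1/p\le1$.

**Lemma 1.** *We have $D=L^{-1}\sum_BP_BR_B+E$, where $\int_{I_K}|E|^2\ll K/L$ for every $K\ge1$.*

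*Proof.* Let $\omega(n)$ and $\omega_2(n)$ count the $p\in\mathcal P$ with $p\mid n$ and with $p^2\mid n$, respectively. Write $\sum_BP_BR_B=\sum c(n)n^{-1+is}$. Then $c$ is supported in $(N,2(1+1/L)N]$, and $|c(n)|\le\omega(n)$. For $(1+1/L)N<n\le2N$,
$$c(n)=\sum_{p\in\mathcal P,\ p\mid n}g(p)g(n/p)=g(n)\omega(n)+O(\omega_2(n)).$$
So the coefficient of $n^{-1+is}$ in $E$ vanishes outside $(N,4N]$. It is $O(|\omega(n)/L-1|+\omega_2(n)/L)$, with an additional $O(1)$ for $O(N/L)$ values of $n$.

The Turán–Kubilius inequality gives $\sum_{n\le4N}(\omega(n)-L)^2\ll NL$. Also $\sum_{n\le4N}\omega_2(n)^2\ll N$. Thus the squares of the coefficients sum to $O(N/L)$, and (3) applies. ∎

**Lemma 2.** *Let $B$ be a block, $z=y_B\le Y\le N$, $k=\lceil\log Y/\log z\rceil$ and $0<\alpha\le\frac12$. Let $R(s)=\sum_{N/Y\le m\le2N/Y}r_mm^{-1+is}$ with $|r_m|\le1$. Then*
$$\int_{\{s\in I_K:\ |P_B(s)|>z^{-\alpha}\}}|R|^2\ll KY^{2\alpha}z^2(2k^2)^k.$$

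*Proof.* We have $Y\le z^k\le Yz$. So $P_B^kR=\sum a(n)n^{-1+is}$ is supported on $N\le n\le2^{k+1}zN$. Moreover $|a(n)|\le k!\,d_B(n)$, where $d_B(n)$ counts the divisors of $n$ composed of primes in $B$. Since
$$\sum_{n\le x}d_B(n)^2\le x\prod_{p\in B}\Big(1+\sum_{i\ge1}\frac{2i+1}{p^i}\Big)\ll x,$$
we get $\sum|a(n)|^2n^{-2}\ll k!^2/N$. By (3), the integral in the statement is at most
$$z^{2k\alpha}\int_{I_K}|P_B^kR|^2\ll(Yz)^{2\alpha}K2^kz\,k!^2.\qquad∎$$

The next lemma is a form of the Halász–Montgomery inequality.

**Lemma 3.** *Let $K\le N^{0.01}$ and $N^{0.99}\le M\le N$, and let $\mathcal U\subset I_K$ have measure at most $N^{1/5}$. If $R(s)=\sum_{M<m\le2M}r_mm^{-1+is}$ with $|r_m|\le1$, then $\int_{\mathcal U}|R|^2\ll1$.*

*Proof.* Put
$$\kappa(u)=\sum_{m\ge1}e^{-m/M}m^{iu}=\frac1{2\pi i}\int_{\Re w=2}\zeta(w-iu)\Gamma(w)M^w\,dw.$$
Move the line to $\Re w=\frac12$ and use $\zeta(\frac12+it)\ll(1+|t|)^{1/4}$. This gives
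$$\kappa(u)\ll M|\Gamma(1+iu)|+M^{1/2}(1+|u|)^{1/4}.$$
For a unit vector $\phi\in L^2(\mathcal U)$, Cauchy–Schwarz in $m$ and Schur's test give
$$\Big|\int\phi R\Big|^2\ll\frac1M\iint\phi(s)\overline{\phi(s')}\kappa(s-s')\,ds\,ds'\ll1+N^{1/5}M^{-1/2}(KN)^{1/4}\ll1.\qquad∎$$

For large integers $j$, let
$$\mathcal P_j=\{p:\ j^3\le\log\log p<j^3+j^2\},\qquad\alpha_j=\frac1{12}-\frac1j\ge\frac1{24}.$$
By Mertens' theorem, $\sum_{p\in\mathcal P_j}1/p=j^2+O(1)$. The number $b_j$ of blocks of $\mathcal P_j$ is $O(j^2e^{j^3+j^2})$. Hence $b_j\le(\log y)^2$ for every $y\in\mathcal P_j$. Define
$$\mathcal E_j=\{s\in I_K:\ |P_B(s)|>y_B^{-\alpha_j}\text{ for some block $B$ of }\mathcal P_j\}.$$

**Proposition 4.** *For each sufficiently large $j_0$ there is $A=A(j_0)$ with the following property. If $K\ge1$, $N\ge N_0(K,j_0)$ and $g\in\mathcal M$, then $D=D_1+D_2$ on $\mathcal E_{j_0}$, where*
$$\int_{\mathcal E_{j_0}}|D_1|\le A,\qquad\int_{\mathcal E_{j_0}}|D_2|^2\ll K/j_0.$$

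*Proof.* Let $J$ be the least integer with $e^{J^3}\ge(\log\log N)^2$. For large $N$ we have $J>j_0$ and
$$(\log\log N)^2\le\log z\le(\log\log N)^3\qquad(z\in\mathcal P_J). \tag{5}$$
The set $\mathcal E_{j_0}$ is covered by $\mathcal E_J$ and the sets $\mathcal E_{j-1}\setminus\mathcal E_j$ with $j_0<j\le J$.

*Step 1: the sets $\mathcal E_{j-1}\setminus\mathcal E_j$.* Apply Lemma 1 to $\mathcal P_j$. On $I_K\setminus\mathcal E_j$,
$$|D|^2\le2|E|^2+2b_j\sum_By_B^{-2\alpha_j}|R_B|^2.$$
Bound $\int_{\mathcal E_{j-1}}|R_B|^2$ by applying Lemma 2 to each block of $\mathcal P_{j-1}$, with $Y=y_B$. Since $\alpha_j-\alpha_{j-1}\ge j^{-2}$,
$$\int_{\mathcal E_{j-1}\setminus\mathcal E_j}|D|^2\ll\frac K{j^2}+K\max_{y\in\mathcal P_j,\ z\in\mathcal P_{j-1}}y^{-2/j^2}(\log y)^6z^2(2k^2)^k,$$
where $k=\lceil\log y/\log z\rceil$. The definition of $\mathcal P_j$ gives
$$\log z\le e^{-j^2}\log y,\qquad\log\log y+k\log(2k^2)\ll j^3e^{-(j-1)^3}\log y.$$
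For $j$ above an absolute constant, the expression inside the maximum is therefore at most $y^{-1/j^2}\le j^{-2}$. Summing over $j$ gives
$$\int_{\mathcal E_{j_0}\setminus\mathcal E_J}|D|^2\ll K/j_0. \tag{6}$$

*Step 2: the size of $\mathcal E_J$.* Apply Lemma 2 to each block of $\mathcal P_J$, with $Y=N$ and $R=1$. By (5), $b_Jz^2(2k^2)^k=N^{o(1)}$. So $\mathcal E_J$ has measure at most $N^{1/6+o(1)}\le N^{1/5}$.

*Step 3: the decomposition on $\mathcal E_J$.* Apply Lemma 1 to
$$\mathcal P=\{p:\ (\log N)^{9/10}\le\log p<e^{j_0}(\log N)^{9/10}\}.$$
Here $L=j_0+o(1)$, and there are $O_{j_0}((\log N)^{9/10})$ blocks. Lemma 3 gives $\int_{\mathcal E_J}|R_B|^2\ll1$ for each block $B$.

Let $\mathcal V_B=\{s\in I_K:|P_B(s)|>1/\log N\}$. For any $1$-separated $\mathcal T\subset\mathcal V_B$, (4) gives
$$\frac{|\mathcal T|}{(\log N)^2}\le\sum_{s\in\mathcal T}|P_B(s)|^2\ll(\log N)^{-9/5}\big(1+|\mathcal T|e^{-(\log N)^{1/6}}\big).$$
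By the first inequality, the last term can be absorbed into the middle sum. Covering $\mathcal V_B$ by unit intervals, we conclude that $\int_{\mathcal V_B}|P_B|^2\ll(\log N)^{-9/5}$.

Set
$$D_1=1_{\mathcal E_J}L^{-1}\sum_B1_{\mathcal V_B}P_BR_B,\qquad D_2=D-D_1.$$
By Cauchy–Schwarz, each block contributes $O((\log N)^{-9/10})$ to $\int|D_1|$. Hence $\int|D_1|=O_{j_0}(1)$. Finally,
$$\|D_2\|_{L^2(\mathcal E_J)}\le\|E\|_{L^2(I_K)}+\frac1{\log N}\sum_B\|R_B\|_{L^2(\mathcal E_J)}\ll\sqrt{K/j_0}$$
for large $N$. Together with (6), this proves the proposition. ∎

## 3. An inverse theorem

Write $\widehat F(s)=\int_0^\infty F(t)t^{-1-is}\,dt$. The Kátai–Bourgain–Sarnak–Ziegler criterion asks that the correlations of $F(am)$ and $F(bm)$ be small. The following theorem asks only that they be close to the corresponding integrals.

**Theorem 5.** *Given $\varepsilon>0$ and $C\ge1$, there are $\delta>0$, $N_0$ and a finite set $\mathcal R\subset\mathbb Q_{>0}$ with the following property. Let $N\ge N_0$ and $g\in\mathcal M$. Let $F:\mathbb R\to\mathbb C$ be $C$-Lipschitz and supported in $[N,2N]$, with $|F|\le1$. Suppose that*
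$$\Big|\sum_{m\ge1}\frac{F(am)\overline{F(bm)}}m-\int_0^\infty F(at)\overline{F(bt)}\,\frac{dt}t\Big|\le\delta\qquad(a,b\in\mathcal R), \tag{7}$$
*and that $|\sum_ng(n)F(n)/n|\ge\varepsilon$. Then there is a real $s$ with*
$$|s|\le N/\delta,\qquad|D(s)|\ge\delta,\qquad|\widehat F(s)|\ge\delta.$$

*Proof.* We will choose $K$, $j_0$, $\delta$ and $N_0$ in this order, with $\delta\le\min(1/K,1/A(j_0))$. Suppose there is no such $s$. Then $\min(|D|,|\widehat F|)<\delta$ on $I_K$.

*Mellin inversion.* Plancherel's theorem gives $\int|\widehat F|^2\ll1$ and $\int s^2|\widehat F|^2\ll C^2N^2$. Suppose a function $Q$ satisfies $\int_{I_{K'}}|Q|^2\ll\beta K'$ for all $K'\ge1$. Then Cauchy–Schwarz on dyadic ranges gives
$$\int_{\mathbb R}|Q\widehat F|\ll C\sqrt\beta,\qquad\int_{\mathbb R\setminus I_K}|Q\widehat F|\ll C\sqrt{\beta/K}. \tag{8}$$
Also $\widehat F\in L^1$, so
$$2\pi\sum_n\frac{g(n)F(n)}n=\int_{\mathbb R}D\widehat F.$$

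*A cutoff made of finitely many rescalings.* Let $B$ range over the blocks of $\mathcal P_{j_0}$, and put $\eta_B=y_B^{-\alpha_{j_0}}$. For large $j_0$ we have $\sum_B\eta_B\le1/j_0$. By the Weierstrass theorem, choose polynomials $\chi_B:[0,1]\to[0,1]$ with
$$\chi_B\ge1-\frac1{j_0b_{j_0}}\ \text{ on }[0,\eta_B^2],\qquad\chi_B\le\eta_B\ \text{ on }[4\eta_B^2,1].$$
Set $\psi(s)=\prod_B\chi_B(|P_B(s)|^2)$. Then $0\le\psi\le1$, and
$$|\psi P_B|\le2\eta_B\ \text{ on }\mathbb R,\qquad1-\psi\le1/j_0\ \text{ on }I_K\setminus\mathcal E_{j_0}. \tag{9}$$
Expanding the product gives
$$\psi(s)P_B(s)=\sum_{r\in\mathcal R}c_{B,r}r^{is},\qquad\sum_r|c_{B,r}|=O_{j_0}(1),$$
where the finite set $\mathcal R\subset\mathbb Q_{>0}$ depends only on $j_0$.

*The integral of $\psi D\widehat F$.* Apply Lemma 1 to $\mathcal P_{j_0}$. By (8), the error $E$ contributes $O(C/j_0)$.

Put $F_B(t)=\sum_rc_{B,r}F(rt)$, so that $\widehat{F_B}=\psi P_B\widehat F$. By Mellin inversion and Cauchy–Schwarz,
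$$\Big|\frac1{2\pi}\int\psi P_BR_B\widehat F\Big|^2=\Big|\sum_{N/y_B<m\le2N/y_B}\frac{g(m)F_B(m)}m\Big|^2\ll\sum_{m\ge1}\frac{|F_B(m)|^2}m.$$
Expand the square and apply (7). The last sum equals
$$\int_0^\infty|F_B(t)|^2\frac{dt}t+O_{j_0}(\delta)=\frac1{2\pi}\int|\psi P_B\widehat F|^2+O_{j_0}(\delta).$$
By (9), this is $O(\eta_B^2)$ once $\delta$ is small in terms of $j_0$. Summing over $B$ gives
$$\int\psi D\widehat F\ll C/j_0.$$

*The integral of $(1-\psi)D\widehat F$.* By (8), the range $\mathbb R\setminus I_K$ contributes $O(C/\sqrt K)$. By (9), the range $I_K\setminus\mathcal E_{j_0}$ contributes $O(\sqrt K/j_0)$.

Split $\mathcal E_{j_0}=\mathcal E'\sqcup\mathcal E''$, with $|\widehat F|<\delta$ on $\mathcal E'$ and $|D|<\delta$ on $\mathcal E''$. Proposition 4 gives
$$\int_{\mathcal E'}|D\widehat F|\ll\delta A+\sqrt{K/j_0}.$$
On $\mathcal E''$ we have $|D|^2\le\delta|D_1|+\frac12|D|^2+\frac12|D_2|^2$. Hence $\int_{\mathcal E''}|D|^2\ll\delta A+K/j_0$, and Cauchy–Schwarz bounds $\int_{\mathcal E''}|D\widehat F|$.

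Altogether,
$$\Big|\sum_n\frac{g(n)F(n)}n\Big|\ll\frac C{\sqrt K}+\frac C{j_0}+\sqrt{\frac K{j_0}}+\sqrt{\delta A(j_0)}.$$
Choosing $K$, then $j_0$, then $\delta$ makes the left side smaller than $\varepsilon$. This is a contradiction. ∎

## 4. Proof of Theorem A

**Lemma 6.** *Assume (W), and let $f\in C(X)$ and $a,b>0$. As $\ell\to\infty$,*
$$\Delta_{a,b}(\ell):=\sup_{x,y}\frac1\ell\Big|\sum_{h=0}^{\ell-1}f(T_{ah}x)\overline{f(T_{bh}y)}-\int_0^\ell f(T_{at}x)\overline{f(T_{bt}y)}\,dt\Big|\to0.$$
*If $f$ has integral zero for every flow-invariant probability measure, then as $H\to\infty$,*
$$\Omega(H):=\sup_{x\in X,\ \theta\in\mathbb R}\Big|\frac1H\int_0^Hf(T_tx)e(\theta t)\,dt\Big|\to0.$$

*Proof.* Put $S_t=T_{at}\times T_{bt}$, and let $\rho$ be an ergodic $S_1$-invariant probability measure. Then $\bar\rho=\int_0^1(S_t)_*\rho\,dt$ is ergodic for the flow. By (W) it is weakly mixing, hence ergodic for $S_1$. By extremality, $(S_t)_*\rho=\bar\rho$ for almost every $t$, and so $\rho=\bar\rho$. By ergodic decomposition, every $S_1$-invariant probability measure is flow-invariant.

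Take any $\ell_i\to\infty$ and any points $(x_i,y_i)$. Along a subsequence, the discrete empirical measures converge to an $S_1$-invariant measure $\rho$. The continuous empirical measures then converge to $\int_0^1(S_t)_*\rho\,dt=\rho$. This proves the first claim.

For the second, choose $H_i\to\infty$, $x_i$ and $\theta_i$ realizing $\limsup\Omega(H)$. We may assume that the empirical measures of the orbit segments converge to an invariant measure $\nu$. Averaging over shifts in $[0,R]$ and applying Cauchy–Schwarz gives, for each $R>0$,
$$\limsup_H\Omega(H)^2\le\frac1{R^2}\int_0^R\!\!\int_0^R\Big|\int(f\circ T_{u-v})\bar f\,d\nu\Big|\,du\,dv.$$
Property (W), applied to measures on the diagonal, shows that the ergodic components of $\nu$ are weakly mixing. So the right side tends to $0$ as $R\to\infty$, by dominated convergence. ∎

We now prove Theorem A. Property (W) is invariant under rescaling and reversing time, so take $\tau=1$. The functions $r^{-1}\int_0^rf\circ T_t\,dt$ converge uniformly to $f$ as $r\to0$, and have the same integrals against invariant measures. We may therefore assume that $|f|\le1$ and that each $t\mapsto f(T_tx)$ is $C$-Lipschitz.

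By (1), for $H'\le N$ we have
$$\mathcal S(N,H')\le2\mathcal S(2N,H)+2H/H'.$$
So, by dyadic summation, it suffices to prove the following. For every $\varepsilon>0$ there is $H$ such that
$$\sum_{N<n\le2N}\Phi_H(n)<3\varepsilon N \tag{10}$$
for all large $N$. In part 2, the threshold for $N$ must be independent of $g$.

Take $\delta$ and $\mathcal R$ from Theorem 5 for the parameters $\varepsilon$ and $C+1$. Fix a large $H$, let $N$ be large in terms of $H$, and suppose (10) fails.

*Gluing orbit segments.* By pigeonholing modulo $H$, there is a progression $(n_i)$ of difference $H$ in $(N,2N-H]$ with
$$\sum_iH\Phi_H(n_i)\ge3\varepsilon N-H.$$
Choose $x_i\in X$ and $|c_i|=1$ with $c_i\sum_{h=1}^Hg(n_i+h)f(T_hx_i)=H\Phi_H(n_i)$. Define
$$F(n_i+u)=c_i\min(1,u,H-u)\,f(T_ux_i)\qquad(0\le u\le H),$$
and put $F=0$ elsewhere. Then $F$ is $(C+1)$-Lipschitz and supported in $[N,2N]$, with $|F|\le1$. Moreover,
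$$\Big|\sum_n\frac{g(n)F(n)}n\Big|\ge\frac{3\varepsilon}2-O\Big(\frac1H+\frac HN\Big)\ge\varepsilon.$$

*Checking (7).* Let $a,b\in\mathcal R$; constants may now depend on $\mathcal R$. Put $\ell=\lfloor\sqrt H\rfloor$, and cut the line into intervals $[m,m+\ell)$ with $m\in\ell\mathbb Z$. Only $O(N/\ell)$ of them meet the support of $F(at)\overline{F(bt)}$, and these have $m\asymp N$.

On at most $O(N/H)$ of these intervals, $at$ or $bt$ comes within distance $1$ of some $n_i$ or $n_i+H$. They contribute $O(\ell/H)$ to (7). On each remaining interval,
$$F(at)\overline{F(bt)}=c\,f(T_{a(t-m)}x)\overline{f(T_{b(t-m)}y)}$$
for some $x,y\in X$ and $|c|=1$. Replacing the weight $1/t$ by $1/m$ costs $O(\ell/N)$ in total. So the left side of (7) is
$$O\big(\Delta_{a,b}(\ell)+\ell/H+\ell/N\big).$$
By Lemma 6, this is at most $\delta$ when $H$ is large.

*Conclusion.* Theorem 5 gives $|s|\le N/\delta$ with $|D(s)|\ge\delta$ and $|\widehat F(s)|\ge\delta$.

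For $g=\mu$, the Vinogradov–Korobov zero-free region gives the standard estimate $\sup_{|s|\le N^2}|D(s)|\to0$. This contradiction proves part 1.

For part 2, note that for $0\le u\le H$,
$$(n_i+u)^{-1-is}=n_i^{-1-is}\big(e^{-isu/n_i}+O(H^2/(\delta N))\big).$$
Therefore $\widehat F(s)\ll\Omega(H)+1/H+H^2/(\delta N)$. By Lemma 6, this contradicts $|\widehat F(s)|\ge\delta$ when $H$, and then $N$, are large. None of the thresholds depends on $g$. ∎

## 5. Proof of Theorem B

The product of two rescalings of a unipotent flow on $G/\Gamma$ is a unipotent flow on $(G\times G)/(\Gamma\times\Gamma)$. So the following proposition suffices. We give a direct proof by renormalization.

**Proposition 7.** *Let $G$ be connected and semisimple, $\Gamma$ a cocompact lattice, and $U\in\mathfrak g$ with $\operatorname{ad}U$ nilpotent. Every ergodic invariant probability measure $\nu$ of $u_t=\exp(tU)$ on $G/\Gamma$ is weakly mixing.*

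*Proof.* We may assume $U\ne0$. By Ratner's measure classification [R2], $\nu$ is the $L$-invariant probability measure on a closed orbit $Y$ of a closed connected subgroup $L\supset\{u_t\}$. Let $\mathfrak l$ be the Lie algebra of $L$, let $d=\dim\mathfrak l$, and let $v$ span $\bigwedge^d\mathfrak l$.

Give $G/\Gamma$ the metric induced by a right-invariant metric on $G$. For $\gamma\in G$, the $d$-dimensional volume of $\gamma Y$ is
$$\operatorname{vol}(Y)\,\|\operatorname{Ad}(\gamma)v\|/\|v\|.$$
By compactness, the maps $W\mapsto\exp(W)y$, for $y\in G/\Gamma$, are uniformly bi-Lipschitz embeddings of a fixed small ball of $\mathfrak g$. The set $\gamma Y$ contains the image under such a map of the intersection of this ball with $\operatorname{Ad}(\gamma)\mathfrak l$. Hence
$$\inf_{\gamma\in G}\|\operatorname{Ad}(\gamma)v\|>0. \tag{11}$$

By the Jacobson–Morozov theorem, $U$ lies in an $\mathfrak{sl}_2$-triple $(U,Z_0,V)$ with $[Z_0,U]=2U$. Let $\mathfrak g_k$ be the eigenspace of $\operatorname{ad}Z_0$ with eigenvalue $k\in\mathbb Z$. Put $\mathfrak l^k=\mathfrak l\cap\bigoplus_{i\ge k}\mathfrak g_i$. Let $\mathfrak m_k$ be the projection of $\mathfrak l^k$ to $\mathfrak g_k$, and let $\mathfrak m=\bigoplus_k\mathfrak m_k$. A basis of $\mathfrak l$ adapted to this filtration shows that the lowest non-zero weight component $v_0$ of $v$ spans $\bigwedge^d\mathfrak m$.

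Since $\operatorname{ad}U$ preserves $\mathfrak l$ and is nilpotent, $U$ annihilates $v$, and hence also $v_0$. So $v_0$ is a highest weight vector, of some weight $w\ge0$. If $w>0$, then $\operatorname{Ad}(\exp rZ_0)v\to0$ as $r\to-\infty$, contrary to (11). Thus $w=0$ and the whole triple annihilates $v_0$. Therefore $\mathfrak m$ is an $\mathfrak{sl}_2$-submodule of $\mathfrak g$.

It follows that $[U,\mathfrak m_k]=\mathfrak m_{k+2}$ for $k\ge0$. Equivalently, $\mathfrak l^{k+2}=[U,\mathfrak l^k]+\mathfrak l^{k+3}$. Iterating gives $\mathfrak l^2=[U,\mathfrak l^0]$. Since $U\in\mathfrak l^2$, there is $Z\in\mathfrak l$ with $[Z,U]=U$.

The maps $\exp(rZ)$ preserve $\nu$. If $\phi$ were an eigenfunction of frequency $\theta\ne0$, then $\phi\circ\exp(rZ)$ would have frequency $e^r\theta$. This would give uncountably many orthogonal non-zero vectors in the separable space $L^2(\nu)$. ∎

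## 6. Proofs of Theorems C and D

**Lemma 8.** *Suppose that every ergodic invariant measure of a continuous flow on a compact metric space is either a point mass or weakly mixing with FEJ. Then the flow has property (W).*

*Proof.* An ergodic measure $\rho$ of $T_{at}\times T_{bt}$ is a joining of two weakly mixing flows. If it is the product joining, it is weakly mixing. Otherwise its conditional measures $\rho_y$ over the second coordinate are finitely supported, because FEJ is invariant under rescaling.

Suppose $\phi$ is an eigenfunction for $\rho$ with $|\phi|=1$ and frequency $\theta\ne0$. For each integer $k\ne0$, the function $y\mapsto\int\phi^k\,d\rho_y$ satisfies the eigenfunction equation of frequency $k\theta$ for the second flow. It therefore vanishes almost everywhere. So $\phi_*\rho_y$ is Lebesgue measure on the circle for almost every $y$. This contradicts finite support. ∎

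The next lemma is a version of the transfer argument of [AKLR], who credit Huang, Wang and Zhang.

**Lemma 9.** *Let $T$ and $S$ be homeomorphisms of compact metric spaces $X$ and $Y$, with invariant probability measures such that $(X,\nu,T)\cong(Y,\nu',S)$. Let $f\in C(X)$ and $\varepsilon>0$. There are $f'\in C(Y)$ with $\int f'd\nu'=\int f\,d\nu$, and functions $d_H\in C(X)$ with $\int d_H\,d\nu\le\varepsilon$, such that*
$$\Big|\sum_{n\in I}g(n)f(T^nx)\Big|\le\sum_{n\in I}\big(\Phi'_H(n)+d_H(T^nx)\big)+2H\|f\|_\infty \tag{12}$$
*for all $H$, $x$, $g\in\mathcal M$ and intervals $I\subset\mathbb N$. Here $\Phi'_H$ is defined using $(S,f')$.*

*Proof.* Let $\pi:X\to Y$ be the isomorphism. Choose $f'$ with the required integral and with $\|f-f'\circ\pi\|_{L^1(\nu)}\le\varepsilon$. The function
$$d_H(x)=\min_{y\in Y}\frac1H\sum_{h=1}^H|f(T^hx)-f'(S^hy)|$$
is continuous. Taking $y=\pi(x)$ shows that $\int d_H\,d\nu\le\varepsilon$. Also
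$$\Big|\frac1H\sum_{h=1}^Hg(n+h)f(T^{n+h}x)\Big|\le\Phi'_H(n)+d_H(T^nx).$$
Sum this over $n\in I$, as in (1). ∎

*Proof of Theorem C.* By [DE], the given flow is isomorphic to a uniquely ergodic continuous flow on a compact metric space $Y$. By Lemma 8, Theorem A applies to that flow. Apply Lemma 9, with $S$ the appropriate time map, and write $\mathcal S'$ for the averages of $\Phi'_H$.

Fix $H$. By unique ergodicity of $T$, the Birkhoff averages of $d_H$ of length $H'$ are at most $2\varepsilon$ everywhere once $H'$ is large. For such $H'$ and $N\ge H'$, (12) gives
$$\mathcal S(N,H')\le2\mathcal S'(2N,H)+2\varepsilon+2H\|f\|_\infty/H'.$$
Let $H'\to\infty$, then $H\to\infty$, then $\varepsilon\to0$. Both assertions follow from Theorem A. ∎

*Proof of Theorem D.* We use two known facts about the flows in the statement. Each minimal component, with normalized area, is mixing and has the switchable Ratner property [KKU, Theorem 1.1 and Corollary 1.5]. Each is represented by a special flow over a uniquely ergodic interval exchange, with roof bounded below [KKU, §§1–2]. By [FK, Theorem 4], each component has FEJ.

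Let $X$ be the closure of a minimal component, and let $\nu$ be an ergodic measure on $X$ that is not a point mass at a saddle. By Poincaré recurrence, $\nu$ gives no mass to separatrices. So it induces an invariant measure for the interval exchange, which is finite because the roof is bounded below. By unique ergodicity, $\nu$ is normalized area. Lemma 8 and Theorem A therefore apply to $X$.

Every orbit outside the closures of the minimal components is periodic or converges to a fixed point. For these orbits, and for $\tau=0$, (2) follows from Davenport's estimate $\sum_{n\le N}\mu(n)e(n\alpha)=o(N)$. For $\tau=0$, strong MOMO is Theorem A for the one-point flow. ∎

## 7. Proof of Theorem E

By Theorem B we may assume that $X=\mathrm{SL}_2(\mathbb R)/\Gamma$ is not compact. By the prime number theorem and uniform approximation, we may assume that $f\in C_c(X)$.

Put $a_N=\operatorname{diag}(N^{-1/2},N^{1/2})$. Let $\operatorname{dist}(x)$ be the hyperbolic distance from the projection of $x$ to a fixed point of the surface. We use two published results.

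- If $r_N=Ne^{-\operatorname{dist}(a_Nx_N)}\to\infty$, then the segments $\{u_tx_N:0\le t\le N\}$ equidistribute for Haar measure $\nu$ [St, Theorem 1].
- For $H=\lfloor N^{1/3}\rfloor$, the main theorem of [MRT] gives
$$\frac1N\sum_{n\le N}\sup_\alpha\Big|\frac1H\sum_{h=1}^H\mu(n+h)e(\alpha h)\Big|\to0. \tag{13}$$

Suppose the theorem fails along a sequence of integers $N$ and points $x_N$. Passing to a subsequence, either $r_N\to\infty$ or $r_N$ is bounded.

*Case 1: $r_N\to\infty$.* Let $\rho$ be a limit of the measures $\frac1N\sum_{n\le N}\delta_{u_nx_N}$ on the compactification. Then $\int_0^1(u_t)_*\rho\,dt=\nu$. Since $\nu$ is ergodic for $u_1$, we get $\rho=\nu$.

The flow $(X,\nu,u_t)$ is mixing and has FEJ. As in the proof of Theorem C, it has a uniquely ergodic model to which Theorem A applies. For each $\varepsilon>0$ and each fixed $H$, Lemma 9 gives
$$\limsup_N\Big|\frac1N\sum_{n\le N}\mu(n)f(u_nx_N)\Big|\le\limsup_N\mathcal S'(N,H)+\varepsilon.$$
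Letting $H\to\infty$ and then $\varepsilon\to0$ gives a contradiction.

*Case 2: $r_N$ is bounded.* For each cusp, fix $\sigma$ with $\sigma u_1\sigma^{-1}\in\Gamma$ fixing that cusp. Let $e_1$ be the first basis vector of $\mathbb R^2$. When $|\gamma e_1|$ is small, the point $\gamma\sigma^{-1}\Gamma$ lies in the cusp at height $|\gamma e_1|^{-2}$. So there is $c_0>0$ such that $f$ vanishes there whenever $|\gamma e_1|<c_0$.

Since $r_N$ is bounded, $a_Nx_N$ has height $\gg N$ in some cusp. Thus $x_N=\gamma\sigma^{-1}\Gamma$, where $\gamma e_1=(v_1,v_2)$ satisfies $v_1=O(1)$ and $v_2=O(1/N)$.

Let $H=\lfloor N^{1/3}\rfloor$ and $n\le N$, and put $w=v_1+nv_2=O(1)$. If $|w|<c_0/2$, then $f(u_{n+h}x_N)=0$ for $1\le h\le H$, provided $N$ is large. Otherwise write
$$u_n\gamma=\bar u\,p,\qquad\bar u=\begin{pmatrix}1&0\\v_2/w&1\end{pmatrix},\qquad p=\begin{pmatrix}w&*\\0&1/w\end{pmatrix}.$$
The point $y=p\sigma^{-1}\Gamma$ is fixed by $u_{w^2}$. Also $u_h\bar uu_{-h}=\mathrm{Id}+O(H^2/N)$. By uniform continuity of $f$,
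$$f(u_{n+h}x_N)=f(u_hy)+o(1)\qquad(1\le h\le H),$$
uniformly in $n$.

The functions $t\mapsto f(u_ty)$ have bounded periods and a common modulus of continuity. By Fejér's theorem, each is within $\varepsilon$ of a trigonometric polynomial with $O_\varepsilon(1)$ terms and coefficients bounded by $\|f\|_\infty$. Averaging over shifts $1\le h\le H$ and applying (13) gives
$$\limsup_N\Big|\frac1N\sum_{n\le N}\mu(n)f(u_nx_N)\Big|\le\varepsilon.$$
Since $\varepsilon$ is arbitrary, this is again a contradiction. ∎
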